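# Polynomial Maps of Spheres and Homotopy Classes of Odd Order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a nonzero element of odd order of $\pi_n(S^m)$ contains a real polynomial map $S^n\to S^m$ if and only if no power of 2 lies in $(m,n]$. Thus, away from the prime 2, the obstruction found by Wood in 1968 is the only one.

---

Let $S^n\subset\mathbb R^{n+1}$ and $Q^n\subset\mathbb C^{n+1}$ be the sets of real and of complex solutions of $x_1^2+\dots+x_{n+1}^2=1$. The inclusion $S^n\subset Q^n$ is a homotopy equivalence. A map between real (respectively complex) algebraic sets is *polynomial* if its components are given by real (respectively complex) polynomials. Our main result is the following.

**Theorem 1.** *Let $\alpha\in\pi_n(S^m)$ be a nonzero element of odd order. Then:*

*(a) $\alpha$ is represented by a polynomial map $S^n\to S^m$ if and only if no power of 2 lies in $(m,n]$.*

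*(b) In that case, every continuous map representing $\alpha$ is a uniform limit of polynomial maps $S^n\to S^m$.*

If $q$ is even and $r<q$, the odd torsion of $\pi_{q+r}(S^q)$ maps isomorphically onto that of the stable $r$-stem. So we obtain the exact dimension in which a stable class becomes polynomial.

**Corollary 1.** *Let $q$ be the least power of 2 greater than $r$. Every nonzero element of odd order of the stable $r$-stem is represented by a polynomial map $S^{q+r}\to S^q$, and by no polynomial map $S^{m+r}\to S^m$ with $m<q$.*

For instance, $\beta_1\in\pi_{10}^S$ is represented by a polynomial map $S^{26}\to S^{16}$. Theorem 1 rests on a passage from complex maps to real ones, which is valid for other sources too.

**Theorem 2.** *Let $q\ge4$ be a power of 2 and let $m>q$ be odd. Let $X$ be a smooth irreducible closed real subvariety of a product of spheres of dimensions less than $2q$, and let $F:X(\mathbb C)\to Q^m$ be a polynomial map. Then $F|_{X(\mathbb R)}$, followed by a map $Q^m\to S^m$ whose degree is a suitable power of 2, is homotopic to a polynomial map $X(\mathbb R)\to S^m$.*

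The problem of finding polynomial representatives of homotopy classes goes back to Baum [7]. Wood [18, Theorem 2] proved that all polynomial maps $S^n\to S^m$ are constant when $(m,n]$ contains a power of 2, which is the "only if" part of (a). For $n=m$ the problem is solved. Wood [18] treated odd $n$, Turiel [17] odd degrees on even spheres, and Qian and Tang [15] the remaining degrees. For $n>m$ the literature provides, as far as we know, only particular families, such as the Hopf constructions of normed bilinear maps.

Because of his obstruction, Wood [19] proposed to study complex polynomial maps $Q^n\to Q^m$ instead. Asok, Bachmann and Hopkins [1] have recently shown that these represent every class, but they need not preserve the real points. For real maps with denominators see [6]. Theorem 1 answers the original real question at all odd primes and in all dimensions. Our construction multiplies classes by a power of 2, so it does not settle the 2-primary case.

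The idea of the proof is to turn a complex map into a real map with poles, and then to remove the poles. They are removed by an approximation theorem (Lemma 4), analogous to Kneser's strong approximation theorem for definite orthogonal groups. Clearing denominators with commutators is a device from unstable $K$-theory, as in Bak [5]. The proof of (b) is the argument of [15, §5].

We begin with some notation. Let $A$ be a finitely generated $\mathbb R$-algebra and $X=\operatorname{Spec}A$. We give $A^N$ its standard form $\langle\ ,\ \rangle$ and its standard basis $\varepsilon_1,\dots,\varepsilon_N$. We write $|u|^2=\langle u,u\rangle$, and $R_u$ for the reflection in $u$. Put $G=G_N=SO_N$, with Lie algebra $\mathfrak g$, and $[g,h]=ghg^{-1}h^{-1}$. Then

$$[g,h]-1=\big((g-1)(h-1)-(h-1)(g-1)\big)g^{-1}h^{-1}.\tag{1}$$

For $N\ge5$, the group $G(\mathbb C)$ is simple modulo its centre and $G(\mathbb R)$ is Zariski dense in it. Hence:

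$$\text{if } g,h\in G(\mathbb C)\text{ are noncentral, so is }[g,chc^{-1}]\text{ for some }c\in G(\mathbb R).\tag{2}$$

Call $A$ *$N$-rich* if it is generated by the products $v_iv_j$, where $v$ runs over the vectors of $A^N$ with $|v|^2=1$. This property passes to quotients, to tensor products and to larger $N$. It forces $X(\mathbb R)$ to be compact. The first step is to show that all congruence subgroups of $G(A)$ are then large.

**Lemma 1.** *Let $A$ be an $N$-rich domain, $N\ge5$. Let $P\in X(\mathbb C)$, and let $s\in A$ satisfy $s(P)\ne0$. Then there is $h\in G(A)$ such that $h\equiv1 \bmod s$ and $h(P)$ is noncentral.*

**Proof.** Let $S$ be the set of those $s$ for which such an $h$ exists. It contains 1 and the divisors of its elements, and it is multiplicative by (1) and (2). Put $B=S^{-1}A$. Evaluation at $P$ extends to $B$. We must show that every element of $A$ not vanishing at $P$ is a unit of $B$.

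*(i) If $g\in G(B)$, $g\equiv1\bmod sB$ and $g(P)$ is noncentral, then $s$ is a unit of $B$.*

We may suppose $s\in A$. Take $\sigma\in S$ such that $\sigma g$ and $\sigma(g-1)/s$ have entries in $A$. By (2) there is $h\in G(A)$ with $h\equiv1\bmod\sigma^2$ and $[g,h](P)$ noncentral. By (1), $[g,h]$ lies in $G(A)$ and is congruent to 1 modulo $s$. So $s\in S$.

*(ii) Let $u\in B^N$ be such that $|u|^2$ is a unit, and put $\sigma=u_1^2+u_2^2$. If neither $\sigma$ nor $|u|^2-\sigma$ vanishes at $P$, then $\sigma$ is a unit.*

First regard the $u_i$ as indeterminates. Let $C$ be the group of real rotations of the plane $\langle\varepsilon_1,\varepsilon_2\rangle$, and let $H$ be generated by $C$ and $R_uCR_u$.

At a complex zero of $\sigma$, the reflection $R_u$ fixes one of the isotropic vectors $w=\varepsilon_1\pm i\varepsilon_2$. There $H$ stabilizes $\mathbb Cw$ and acts trivially on $w^\perp/\mathbb Cw$. The elements of $G(\mathbb C)$ with these two properties form a metabelian group. Since $\sigma$ is squarefree, the second derived group $H''$ is congruent to 1 modulo $\sigma$.

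At $P$, the space $W$ spanned by $\varepsilon_1,\varepsilon_2,u$ is nondegenerate of dimension 3, and $H$ acts trivially on $W^\perp$. The groups $C$ and $R_uCR_u$ are Zariski dense in two tori of $SO(W)$, with axes $u'=u-u_1\varepsilon_1-u_2\varepsilon_2$ and $R_uu'$. We have
$$\langle u',R_uu'\rangle/|u'|^2=1-2|u'|^2/|u|^2\ne\pm1,$$
so the axes span a nondegenerate plane. The two tori therefore lie in no common Borel subgroup, and the connected group they generate is not solvable. Thus some element of $H''$ is nontrivial at $P$. It is noncentral, since it fixes $W^\perp$. Now apply (i).

*(iii) If $a,b\in B$ and $a^2+b^2$ is a unit, then every real binary form in $a,b$ that does not vanish at $P$ is a unit.*

The square of such a form is a product of positive semidefinite quadratic forms $\kappa$. For small $\epsilon>0$ there are real linear forms $u_i$ in $a,b$ with $\epsilon\kappa=u_1^2+u_2^2$ and $a^2+b^2-\epsilon\kappa=u_3^2+u_4^2$. Apply (ii).

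*(iv)* Call $a\in B$ *good* if every real polynomial in $a$ that does not vanish at $P$ is a unit. Polynomials in a good element are good, and so is the inverse of a good unit. By (iii), $a/b$ is good whenever $a^2+b^2$ is a unit and $b(P)\neq0$.

Let $a$ and $b$ be good. We show that $a+b$ is good. After adding a constant to $a$ we may suppose $a(P)\ne b(P)$. For large real $\lambda$ put
$$u=\big(\lambda^2,\ \lambda(a+b)/\sqrt2,\ \lambda(a-b)/\sqrt2,\ ab,\ 0,\dots,0\big).$$
Then $|u|^2=(\lambda^2+a^2)(\lambda^2+b^2)$ is a unit and (ii) applies. So $2\lambda^2+(a+b)^2$ is a unit, and $a+b$ is good. Since $2ab=(a+b)^2-a^2-b^2$, the good elements form a subalgebra.

Finally let $v\in A^N$ satisfy $|v|^2=1$. In a generic real orthonormal basis we have $v_1(P)\ne0$ and $(v_1^2+v_j^2)(P)\ne0,1$ for all $j>1$. By (ii) and (iii), $v_1$ is a unit and the $v_j/v_1$ are good. Then $v_1^{-2}=\sum(v_j/v_1)^2$ is good, hence so are $v_1^2$ and all the $v_iv_j$. As $A$ is rich, all its elements are good. $\square$

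Let $A_n$ be the algebra of polynomial functions on $S^n$, and $A_n^+$ its subalgebra of even functions. Wood's condition enters through the next lemma.

**Lemma 2.** *Let $q\ge4$ be a power of 2, let $2\le n<2q$ and let $N>q$. Then $A_n^+$ and $A_n$ are $N$-rich.*

**Proof.** We first show, for any $n\geq2$ and any $N$, that $A_n^+$ is $N$-rich as soon as there is a nonconstant polynomial map $S^n\to S^{N-1}$. Composing with the surjection $x\mapsto R_x\varepsilon_1$ makes this map even. So the products $v_iv_j$ generate an $O(n+1)$-invariant subalgebra of $A_n^+$ different from $\mathbb R$. It contains a space $\mathcal H_k$ of spherical harmonics with $k\ge1$. Since $\mathcal H_k\cdot\mathcal H_k\supset\mathcal H_2$, it is all of $A_n^+$. In particular $A_{q-1}^+$ is $q$-rich.

Next we construct a nonconstant polynomial map $S^{2q-1}\to S^q$. Its restriction to a suitable great $n$-sphere is then nonconstant too. For $q=4$ take the Hopf map. For $q\ge8$ write the points of $S^{2q-1}$ as $(x,y)\in\mathbb R^q\times\mathbb R^q$, and put $t=|x|^2$.

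By Pfister's theorem [12, Ch. X], there is a $q\times q$ matrix $T(x)$ of homogeneous rational functions with $T^{\mathsf T}T=t\cdot1$. Let $\sigma(x)$ be a form of even degree such that $\sigma T$ is polynomial. Lemma 1 gives $h\in G_q(A_{q-1}^+)$ with $h\neq1$ and $h\equiv1\bmod\sigma^3$. Extend $h$ to be homogeneous of degree 0 in $x$. Then $h-1=\sigma^3\eta/t^l$ for some $l$ and some polynomial matrix $\eta$.

Take $k>2l$ odd. As in [17], write the positive polynomial $1+t+\dots+t^{k-1}$ as $|\beta(t)|^2$ with $\beta\in\mathbb C[t]$. Identify $\mathbb R^q$ with $\mathbb C^{q/2}$ and put
$$\psi'=2t^{(k-1)/2}\beta(t)\,T(x)y,\qquad\psi_0=1-2t^k,\qquad\psi=(\psi',\psi_0).$$
Then $|\psi|^2=1$. With $\nu=\varepsilon_{q+1}$, the unit vector
$$R_\psi hR_\psi\,\nu=\nu-2\psi_0R_\psi(h-1)\psi'$$
is polynomial, because all the denominators cancel. It equals $\nu$ where $y=0$, but not everywhere. Hence $A_n^+$ is $N$-rich.

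It remains to treat $A_n$. Since $\mathcal H_k\cdot\mathcal H_{k+1}\supset\mathcal H_1$, it is enough to find one product $v_iv_j$ that is not even. Let $\xi\in\mathfrak g$ be the standard generator of the rotations of a coordinate plane, and put $C=(1+x_1\xi)(1-x_1\xi)^{-1}$. Its denominator is $1+x_1^2$. Let $P$ be a real point with $x_1=1/2$.

By Lemma 1 and (2), there is $h\in G(A_n^+)$ with $h\equiv1\bmod(1+x_1^2)^2$ and $[C^2,h](P)$ noncentral. Then $g=ChC^{-1}$ lies in $G(A_n)$, and $g(-P)\ne\pm g(P)$. So for some constant unit vector $w$, the vector $v=gw$ satisfies $v(-P)\neq\pm v(P)$. $\square$

**Lemma 3.** *If $A$ is $N$-rich and $N\ge5$, the operators $\operatorname{Ad}g$ with $g\in O_N(A)$ generate $\operatorname{End}_A(\mathfrak g\otimes A)$ as an additive group.*

**Proof.** They generate a ring $\Lambda$. The differences $\operatorname{Ad}g-\operatorname{Ad}g'$ with $g,g'\in G(\mathbb R)$ generate a path-connected additive group, hence a real vector space. This is a nonzero two-sided ideal of the span of $\operatorname{Ad}G(\mathbb R)$, and that span is $\operatorname{End}\mathfrak g$ by Burnside's theorem.

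So $\Lambda\supset\operatorname{End}\mathfrak g$, and $\Lambda=\operatorname{End}\mathfrak g\otimes A_0$ for a subalgebra $A_0\subset A$. The matrix of $\operatorname{Ad}R_v$ has among its entries $1-2v_i^2-2v_j^2$ and $\pm2v_iv_j$, for all $i\ne j$. Hence $A_0=A$. $\square$

A *hyperbolic pair* is a pair of vectors $(e,f)$ with $|e|^2=|f|^2=0$ and $\langle e,f\rangle=1$. For $z$ orthogonal to $e$ and $f$, the *Eichler transformation* $E(e,z)$ is
$$w\mapsto w+\langle w,e\rangle z-\langle w,z\rangle e-\tfrac12|z|^2\langle w,e\rangle e.$$
Call *elementary* any product of transformations $E(e,z)$ and $E(f,z)$.

For a unit $\lambda$, let $D(\lambda)=R_{e+\lambda f}R_{e+f}$. It sends $e$ to $\lambda^{-1}e$ and $f$ to $\lambda f$, and it fixes their orthogonal complement. We shall use the following fact twice:

$$\text{if there is a second hyperbolic pair }(e',f')\text{ orthogonal to }(e,f),\text{ then }D(\lambda^2)\text{ is elementary.}\tag{3}$$

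Indeed, let $D'$ be the analogue of $D$ for the second pair. The transformations $E(e,\mu e')$ and $E(f,\mu f')$ act on $\langle e,f'\rangle$ as elementary $2\times2$ matrices. By Whitehead's lemma, $D(\lambda)D'(\lambda)$ is a product of them. Exchanging $e'$ and $f'$ gives the same for $D(\lambda)D'(\lambda)^{-1}$.

Now let $A$ be a domain, and let $d\in A$ be nonzero and without real zeros. Write $\hat A$ for the $d$-adic completion, and put $A_d=A[1/d]$ and $\hat A_d=\hat A[1/d]$. Give $\hat A_d$ the $d$-adic topology. Then $\hat A$ is open in $\hat A_d$, and an element of $A_d$ whose image lies in $\hat A$ belongs to $A$.

For $s\in A$ comaximal with $d$, let $\Gamma_s$ be the group of those $g\in G(A_d)$ such that $g\equiv1\bmod s$ and $g:X(\mathbb R)\to SO(N)$ is homotopic to 1 relative to the real zeros of $s$.

**Lemma 4.** *Suppose that $A$ is $N$-rich and $N\ge5$, and let $(e,f)$ be a hyperbolic pair in $\hat A^N$. Then every elementary element of $G(\hat A_d)$ is a limit of elements of $\Gamma_s$.*

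**Proof.** Let $U$ be the group of elements of $G(\hat A)$ congruent to 1 modulo $d$. We first show that $U$ lies in the closure of $\Gamma_s$.

Fix $k\geq1$. Consider the $\xi\in\mathfrak g\otimes A$ such that some element of $\Gamma_s\cap G(A)$ is congruent to $1+d^k\xi$ modulo $d^{k+1}$. They form an additive group stable under $\operatorname{Ad}O_N(A)$. By Lemma 3 this group is $\mathfrak g\otimes\mathfrak a$ for an ideal $\mathfrak a$ containing $d$.

Suppose that $\mathfrak a$ has a complex zero $P$. Lemma 1 gives $h\equiv1\bmod s(1+d^{2k})^2$ with $h(P)$ noncentral. Choose a coordinate plane whose standard generator $\xi\in\mathfrak g$ does not commute with $h(P)$, and put $C=(1+d^k\xi)(1-d^k\xi)^{-1}$. Its denominator is $1+d^{2k}$. So $[C,h]$ lies in $G(A)$ and is congruent to 1 modulo $s$. Scaling $\xi$ down to 0 shows that $[C,h]\in\Gamma_s$. But
$$[C,h]\equiv1+2d^k(\xi-h\xi h^{-1})\bmod d^{k+1},$$
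and $\xi-h\xi h^{-1}$ does not vanish at $P$. This contradiction shows that $\mathfrak a=A$ for every $k$. The assertion about $U$ follows by successive approximation.

Now let $l\ge1$. Choose $y,y'\in A^N$ very close to $e+d^lf$ and $e+f$. Then $|y|^2=d^l\sigma$ and $|y'|^2=\sigma'$ with $\sigma\equiv\sigma'\equiv2\bmod d$. The element $r=R_yR_{y'}$ lies in $D(d^l)\,G(\hat A)$.

Put $s'=s(\sigma\sigma')^2$. We have $r\Gamma_{s'}r^{-1}\subset\Gamma_s$. Indeed, the denominators $\sigma\sigma'$ cancel. Also, the conjugate of a null-homotopy extends continuously by 1 over the real zeros of $\sigma\sigma'$, because $r$ is orthogonal elsewhere.

Applying the first part to $s'$, we see that the closure of $\Gamma_s$ contains $rUr^{-1}=D(d^l)\,U\,D(d^l)^{-1}$. In particular it contains $E(e,d^{1-l}z)$ for every $z\in\hat A^N$ orthogonal to $e$ and $f$. Since $l$ is arbitrary and the roles of $e$ and $f$ are symmetric, the lemma follows. $\square$

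As $G(\hat A)$ is open, we obtain a criterion for removing poles.

**Corollary 2.** *Under the hypotheses of Lemma 4, let $\gamma\in G(A_d)$ and suppose that $\gamma=\delta k$, with $\delta\in G(\hat A_d)$ elementary and $k\in G(\hat A)$. Then $\tilde\delta^{-1}\gamma\in G(A)$ for some $\tilde\delta\in\Gamma_s$.*

To verify this criterion we need some known results. Let $N\ge5$, and let $V$ be a smooth affine $\mathbb R$-scheme such that $\mathcal O(V)^N$ contains two orthogonal hyperbolic pairs. Thus $G$ has isotropic rank at least 2 over $V$.

* The elementary elements for the first pair form a normal subgroup $E(V)$ of $G(V)$ [14].
* The quotient $G(V)/E(V)$ does not change when $V$ is replaced by $V\times\mathbb A^1$. For a local ring of $V$, the corresponding quotient injects into that of the fraction field [16].
* Over a field, $E$ is the kernel of the spinor norm [9, Ch. II].
* For $V'$ smooth and affine over $V$, generically trivial $G$-torsors on $V'\times\mathbb A^1$ come from $V'$ ([16]; see also [8, §3.6]).

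By the last fact and [4, Theorem 2.3.2], motivic homotopy classes of maps $V\to G$ are polynomial homotopy classes of morphisms. Together with the second fact, this identifies $G(V)/E(V)$ with the group $[V,G]$ of maps in the motivic homotopy category.

We also use Morel's theory [13]. For $i\ge1$, the motivic homotopy sheaves $\pi_i$ of $G$ are strongly $\mathbb A^1$-invariant sheaves of abelian groups. Their sections over a smooth connected scheme inject into their sections over its function field. Every pointed map from $\mathbb G_m$ to such a sheaf extends to a homomorphism on the Milnor–Witt sheaf $K_1^{MW}$ [13, Theorem 3.37].

**Lemma 5.** *Let $A$ be a smooth domain with real points, let $N\ge6$ be even, and let $F:X(\mathbb C)\to Q^{N-1}$ be a polynomial map. Then there are $d\in A$ without real zeros, a hyperbolic pair in $\hat A^N$ and $\gamma\in G(A_d)$ such that:*

*(a) $\gamma=\delta k$, with $\delta\in G(\hat A_d)$ elementary and $k\in G(\hat A)$;*

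*(b) on $X(\mathbb R)$, the map $\gamma\varepsilon_1$ is $F$ followed by a map $Q^{N-1}\to S^{N-1}$ whose degree is a power of 2.*

**Proof.** Identify $(A\otimes\mathbb C)^{N/2}$ with $A^N$, and let $J$ be multiplication by $i$. Put
$$x=(F_1+iF_2,\ F_3+iF_4,\ \dots).$$
Let $y$ be obtained from $(F_1-iF_2,\ F_3-iF_4,\ \dots)$ by conjugating coefficients. The equation $\sum F_j^2=1$ says that $\langle x,y\rangle=1$ and $\langle Jx,y\rangle=0$. So $d=|x|^2$ has no real zeros. On $X(\mathbb R)$, the map $x/|x|$ is $F$ followed by a retraction $Q^{N-1}\to S^{N-1}$.

Put $\gamma_0=R_xR_{\varepsilon_1}$. The self-map $u\mapsto(R_uR_{\varepsilon_1})^l\varepsilon_1$ of the odd sphere $S^{N-1}$ multiplies the polar angle by $2l$, and has degree $2l$. So every $\gamma=\gamma_0^{2^j}$ satisfies (b). We show that (a) holds for large $j$.

Adjoin to $A$ a square root $\omega$ of $1-d|y|^2$ and invert $\omega(1+\omega)$. This gives an étale $A$-algebra $A^\sharp$, which maps to $\hat A$ by the binomial series. Over $A^\sharp$ put
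$$f=\frac1\omega\Big(y-\frac{|y|^2}{1+\omega}\,x\Big),\qquad e=x-\frac d2f.$$
Then $(e,f)$ and $(Je,Jf)$ are orthogonal hyperbolic pairs. Since $x=e+\frac d2f$, we have
$$\gamma_0=D(d)\,k_0,\qquad k_0=R_{e+f/2}R_{\varepsilon_1}\in G(A^\sharp).$$
Let $V=\operatorname{Spec}A^\sharp[1/d]$ and $\mathcal K=G(V)/E(V)=[V,G]$. It is enough to prove that $\gamma_0^{2^j}=k_0^{2^j}$ in $\mathcal K$ for large $j$.

The Postnikov tower of the motivic localization of $G$ gives a filtration $\mathcal K\supset\mathcal K^1\supset\mathcal K^2\supset\cdots$ by normal subgroups, with $\mathcal K^i=1$ for $i>\dim V$. Here $\mathcal K^1$ consists of the classes that are locally trivial in the Nisnevich topology. For $i\geq 1$, the group $\mathcal K^i/\mathcal K^{i+1}$ is a subquotient of $H^i_{\rm Nis}(V,\pi_i)$, compatibly with conjugation.

Elements of $\mathcal K^1$ act trivially on the sheaves $\pi_i$, so $\mathcal K^1$ is nilpotent. The element $k_0$ has trivial spinor norm. It is therefore elementary over the function fields of $V$, hence over its local rings. So $k_0\in\mathcal K^1$.

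Let $\tau$ denote conjugation by $D(d)$. We claim that, for a suitable $a$, the endomorphism $2^a(\tau-1)$ of each sheaf $\pi_i|_V$, $i\ge1$, is zero. It suffices to check this on $\pi_i(L)$, where $L$ is the function field of a connected étale $V$-scheme.

Let $\xi\in\pi_i(L)$. The pointed map $\lambda\mapsto D(\lambda)\xi-\xi$ on $\mathbb G_m$ induces a homomorphism $\theta:K_1^{MW}(L)\to\pi_i(L)$. By (3), $\theta$ kills every symbol $[\lambda^2]=(1+\langle-1\rangle)[\lambda]$. Symbols generate $K_1^{MW}(L)$ additively, so $\theta$ factors through a module over the Witt ring of $L$. In $L$, the element $-1$ is a sum of fewer than $N$ squares. So the Witt ring is killed by any $2^a\ge2N$ [12, Ch. XI]. Hence $2^a\theta([d])=0$, which proves the claim.

By (3), $D(d)^2=1$ in $\mathcal K$. Put $u=\tau(k_0)k_0^{-1}\in\mathcal K^1$. Then
$$\gamma_0^2=u\,k_0^2,\qquad\tau(u)=u^{-1}.$$
If $w\in\mathcal K^i$ and $\tau(w)=w^{-1}$, the claim gives $w^{2^{a+1}}\in\mathcal K^{i+1}$. By induction, the order of $u$ is a power of 2. In a nilpotent group this implies $(uk_0^2)^{2^j}=(k_0^2)^{2^j}$ for large $j$ [11, Ch. I, §6]. $\square$

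**Proof of Theorem 2.** We may suppose that $X$ has real points. By Lemma 2 its coordinate ring $A$ is $(m+1)$-rich, being a quotient of a tensor product of copies of $A_{2q-1}$. Apply Lemma 5 with $N=m+1$, and then Corollary 2 with $s=1$. The polynomial map $\tilde\delta^{-1}\gamma\varepsilon_1$ is homotopic to $\gamma\varepsilon_1$. $\square$

We turn to Theorem 1. From now on $\alpha\in\pi_n(S^m)$ is nonzero of odd order, and $q\le m<n<2q$ with $q$ a power of 2. The existence of $\alpha$ forces $n-m\ge3$, so $q\ge4$. Since $n\le2m-1$ and $\alpha$ has Hopf invariant zero, $\alpha$ is a suspension, say $\alpha=\Sigma\alpha'$. Therefore composing $\alpha$ on either side with a map of degree $k$ gives $k\alpha$.

Over $\mathbb C$, the quadric $Q^n$ is the motivic sphere $S^{n,\lceil n/2\rceil}$ [3]. Every motivic class of maps from a smooth affine variety to a quadric $Q^m$ contains a polynomial map [4, §4.2].

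**Lemma 6.** *The class $\alpha$ is the complex realization of a pointed motivic class $Q^n\to Q^m$.*

**Proof.** This is a special case of [1, Theorem 3]. As [1] only outlines the proof of that theorem, we derive our case from other results. We may suppose that the order $\ell$ of $\alpha$ is a power of a prime $p$. Put $r=n-m$ and $w=\lceil n/2\rceil-\lceil m/2\rceil$, so that $0\le2w\le r+1$.

Let $\mathbb S$ be the $p$-completed motivic sphere spectrum over $\mathbb C$, and let $\tau\in\pi_{0,-1}\mathbb S$ now denote the usual element, which realizes to a unit. By [10],
$$\pi_{x,y}(\mathbb S/\tau)\cong\operatorname{Ext}_{BP_*BP}^{2y-x,\,2y}(BP_*,BP_*)^\wedge_p.$$
Hence $\pi_{x,y}(\mathbb S/(\ell,\tau))=0$ for $x>2y$. So multiplication by $\tau^w$ maps $\pi_{r+1,w}(\mathbb S/\ell)$ onto $\pi_{r+1,0}(\mathbb S/\ell)$. The latter group maps onto its topological counterpart, by means of constant classes. Taking a Bockstein, we find an integral stable motivic class of bidegree $(r,w)$ that realizes to the stable class of $\alpha$.

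By the motivic Freudenthal theorem [2, Theorem 1], the fibre of $Q^m\to\Omega^{2,1}\Sigma^{2,1}Q^m$ has no homotopy sheaves below degree $2m-1-2\lceil m/2\rceil$. The bound improves for the further suspensions. It is at least $\lfloor n/2\rfloor$, because $n\le2m-1$, and $n\le2m-3$ when $m$ is odd. So the stable class comes from a class $Q^n\to Q^m$.

The realization of this class equals $\alpha$, except that for $n=2m-1$ the two may differ by a multiple of the Whitehead square. In that case $m$ is even and $Q^m\simeq\Sigma Q^{m-1}$. The Whitehead square is then motivic, and we subtract that multiple. $\square$

For even $m$ we need one more map. Define $t\in A_n$ as follows.

* If $n$ is even, write the points of $S^n$ as $(x,z)\in\mathbb R^n\times\mathbb R$, and put $t=(1-z)/2$.
* If $n$ is odd, write them as $(x,y)\in\mathbb R^m\times\mathbb R^{n-m+1}$, and put $t=|y|^2$.

Let $\nu=\varepsilon_{m+1}$. Let $\rho_\theta\in SO(m+1)$ be the rotation through the angle $\theta$ of the plane $\langle\nu,\varepsilon_1\rangle$, and put $\rho=\rho_\pi$.

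**Lemma 7.** *For every $K\ge1$ there is $c\in G_{m+1}(A_n)$ such that $c\equiv1\bmod t^K$ and $c\equiv\rho\bmod(1-t)^K$, and such that $c$ is homotopic to $\rho_{\pi t}$ relative to the zeros of $t(1-t)$.*

**Proof.** Put $P=(1-t)^K+(1+i)t^K$ and $d=P\bar P\in\mathbb R[t]$. The polynomials $P$ and $\bar P$ are coprime, and $d$ is comaximal with $t(1-t)$. Let $c_0$ be the rotation of the plane $\langle\nu,\varepsilon_1\rangle$ given by the complex number $(P/\bar P)^2$. It has the required congruences. Its angle increases from 0 to $\pi$ as $t$ goes from 0 to 1.

The ring $\mathbb R[t]/(d)\cong\mathbb C[t]/(P)$ contains a square root of $-1$. By Hensel's lemma, so does the $d$-adic completion of $A_n$. There $c_0=D(\lambda^2)$, for the pair $(\nu\pm i\varepsilon_1)/\sqrt2$ and for $\lambda=(P/\bar P)^{\pm1}$. A second pair is $(\varepsilon_2\pm i\varepsilon_3)/\sqrt2$, so $c_0$ is elementary by (3). By Lemma 2 we may apply Corollary 2 with $s=t^K(1-t)^K$. Take $c=\tilde\delta^{-1}c_0$. $\square$

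**Proof of Theorem 1(a).** The sphere $S^n$ has polynomial self-maps of every odd degree ([18, Theorem 1] and [17, Theorem 1(a)]). As $\alpha$ has odd order, it is enough to represent $\pm2^i\alpha$ for some $i$. If $m$ is odd, this follows from Lemma 6 and Theorem 2.

Suppose that $m$ is even. We build the map as a suspension when $n$ is even, and as a Hopf construction when $n$ is odd. Put
$$M=S^{n-1},\quad A'=A_{n-1}^+\qquad(n\text{ even}),$$
$$M=S^{m-1}\times S^{n-m},\quad A'=A_{m-1}^+\otimes A_{n-m}^+\qquad(n\text{ odd}).$$
All the spheres occurring in $M$ have odd dimension. The part of $S^n$ where $0<t<1$ is $M\times(0,1)$. The projection $p$ onto $M$ embeds $A'$ in $A_n[1/t(1-t)]$.

Let $\kappa:M\to S^{n-1}$ be the identity or the collapse onto the smash product, as the case may be. Call a map $M\to S^{m-1}$ *admissible* if it is homotopic to $\beta\kappa$ for some $\beta$ with $\Sigma\beta=\pm2^i\alpha$.

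*Step 1: a map into $SO(m)$, with poles.* Motivically $Q^n\simeq\Sigma Y$, where $Y=Q^{n-1}$ for even $n$ and $Y=Q^{m-1}\wedge Q^{n-m}$ for odd $n$. Lemma 6 and the motivic fibre sequence $SO_m\to SO_{m+1}\to Q^m$ over $\mathbb C$ [4] give a class
$$Y\to\Omega Q^m\to SO_m\to Q^{m-1}.$$
The tangent bundle of $S^m$ has Euler number 2. So this class realizes, up to sign, to $\alpha'$ followed by a map of degree 2. Hence there is a polynomial map from the complexification of $M$ to $Q^{m-1}$ whose restriction to $M$ is admissible.

Compose it with the even map $u\mapsto R_u\varepsilon_1$, of degree 2, on each factor of $M$. The result is still admissible, and its components lie in $A'\otimes\mathbb C$.

If $m\ge6$, Lemma 5 gives $d\in A'$ and $\gamma\in G_m(A'_d)$ such that $\gamma\varepsilon_1$ is admissible and $\gamma=\delta k$. Here $\delta$ is elementary and $k\in G_m(\widehat{A'})$.

If $m=4$, then $n=7$ and $M=S^3\times S^3$. It is classical that the quaternionic commutator $xy\bar x\bar y$ generates $\pi_6(S^3)$, and it is even in each variable. In this case let $\gamma$ be left multiplication by a suitable power of it, and take $d=1$ and $\Delta=1$ in Step 2.

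*Step 2: removing the poles.* The algebra $A'$ need not be $m$-rich, so we pass to $G=G_{m+1}$. Put $A=A'\otimes\mathbb R[G]$, and write $g$ for the variable in $G$. The products $(gw)_i(gw)_j$, for constant unit vectors $w$, span the matrix coefficients of the symmetric square of the standard representation. This representation is faithful because $m+1$ is odd, so they generate $\mathbb R[G]$. With Lemma 2, this shows that $A$ is $(m+1)$-rich.

Let $\chi(g)=(1-\langle g\nu,\nu\rangle)/2$, so that $\chi(1)=0$ and $\chi(\rho)=1$. Write $\delta$ as a product of Eichler transformations, and multiply all their parameters $z$ by $\chi(g)$. This gives an elementary element $\delta(g)\in G_m(\hat A_d)$ with $\delta(1)=1$ and $\delta(\rho)=\delta$.

By Lemma 4, $\delta(g)$ is a limit of elements $\tilde\delta(g)\in\Gamma_1\subset G(A_d)$. Put $\Delta(g)=\tilde\delta(g)\tilde\delta(1)^{-1}$. It can be taken arbitrarily close to $\delta(g)$, and it satisfies $\Delta(1)=1$. On real points it is homotopic to 1 through maps that equal 1 at $g=1$. Define
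$$h=\Delta(\rho)^{-1}\gamma,\qquad b=h\rho h^{-1},\qquad\Phi(g)=hgh^{-1}\,b^{-1}\,\Delta(g)\,b\,\Delta(g)^{-1}\nu.\tag{4}$$
This is a unit vector with entries in $A_d$. Since $\gamma\nu=\nu$, we have
$$\Phi(1)=\nu,\qquad\Phi(\rho)=\Delta(\rho)\,b\,\Delta(\rho)^{-1}\nu=\gamma\rho\gamma^{-1}\nu=-\nu.\tag{5}$$

As $\Delta(g)$ tends to $\delta(g)$ in the $d$-adic topology, $h$ tends to $k$ and $b$ tends to $k\rho k^{-1}$. The latter sends $\nu$ to $-\nu$, while $\delta(g)$ and $k$ fix $\nu$. Hence $\Phi(g)$ tends to $kg\nu$, which has entries in $\hat A$. For a close enough approximation, therefore, $\Phi$ has entries in $A$. Thus $\Phi$ is a polynomial map $M\times SO(m+1)\to S^m$.

*Step 3: passing to $S^n$.* Take $c$ as in Lemma 7, and consider $\Phi(p,c)$. Its entries lie in $A_n[1/t(1-t)]$.

By (5), $\Phi-\nu$ is a linear combination of the entries of $g-1$ with coefficients in $A^{m+1}$. After substitution, the orders of the poles of these coefficients along $t=0$ are bounded independently of $K$. So for large $K$ the entries of $\Phi(p,c)-\nu$ lie in $tA_n[1/(1-t)]$. In the same way, those of $\Phi(p,c)+\nu$ lie in $(1-t)A_n[1/t]$. Consequently $\Phi(p,c)$ is a polynomial map $S^n\to S^m$.

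We compute its class. Formula (4) makes sense on real points, and (5) holds, for any continuous $\Delta$ with $\Delta(1)=1$. Since $M$ is compact, we obtain a continuous map on $S^n$ from any such $\Delta$ and any continuous $c$ equal to 1 on $\{t=0\}$ and to $\rho$ on $\{t=1\}$. We may thus deform $\Delta$ to 1 and $c$ to $\rho_{\pi t}$. The map becomes
$$\cos(\pi t)\,\nu+\sin(\pi t)\,\gamma(p)\varepsilon_1.$$
This is the quotient map $S^n\to\Sigma M$ followed by the suspension of $\gamma\varepsilon_1$. The composite of the quotient map with $\Sigma\kappa$ has degree $\pm1$, and $\gamma\varepsilon_1$ is admissible. So the class is $\pm2^i\alpha$. $\square$

**Proof of Theorem 1(b).** Let $G=G_{m+1}$, and let $\mathcal G$ be the uniform closure of $G(A_n)$ in $C(S^n,SO(m+1))$. Let $\mathfrak l$ be the set of continuous maps $\xi:S^n\to\mathfrak g$ such that $\exp(\lambda\xi)\in\mathcal G$ for all real $\lambda$.

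By the Lie product formula, $\mathfrak l$ is a closed vector space. It contains $\mathfrak g$ and is stable under $\operatorname{Ad}O_{m+1}(A_n)$. By Lemmas 2 and 3 it contains $\mathfrak g\otimes A_n$. By the Weierstrass theorem it contains every continuous $\xi$. So $\mathcal G$ contains all null-homotopic maps $S^n\to SO(m+1)$.

Let $f_0$ be a polynomial representative of $\alpha$, given by (a), and let $f$ be any continuous representative. By homotopy lifting, $f=gf_0$ for a null-homotopic map $g:S^n\to SO(m+1)$. Approximating $g$ by elements of $G(A_n)$ proves (b). $\square$
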